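\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\def\v{\mathbf}\def\m{\mathbf}\def\vg{\boldsymbol}\def\s{\mathcal}
\def\P{{\mathrm{P}}}\def\F{\mathbb{F}}

\begin{document}
\begin{center}
{\Large\bf Explicit supersaturated designs of nearly minimal run size}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1cm}\noindent{\bf Abstract}\quad Variable screening with designed covariates calls for an $n\times p$ matrix in which every set of $M$ columns is far from collinear. Random matrices allow $M$ to be nearly as large as $n$. Explicit constructions based on pairwise correlations stop at $M\approx n^{1/2}$, and recent explicit restricted isometries reach $M\approx n^{2/3}$. This paper closes the gap for the restricted eigenvalue, which is the quantity that screening depends on. For all $p$ and $M$ we construct a two-level design with $M^{1+\epsilon}(\log p)^{O(1)}$ runs whose restricted eigenvalue is at least a positive constant, and another with $M(\log p)^{O(1)}$ runs whose restricted eigenvalue is at least $(\log p)^{-O(1)}$. The first can be taken to be a fraction of a two-level factorial, with interactions of all orders as candidate effects. Under this design the ``better fitting, better screening'' rule holds for subsets of size $n^{1-\epsilon}$, and a polynomial-time algorithm finds the true submodel at the optimal signal strength, up to a constant. The second gives deterministic compressed sensing in the Euclidean norm with a number of measurements that is optimal up to logarithmic factors, and explicit subspaces of $\ell_1^p$ of proportional dimension and polylogarithmic distortion. Both are built by stacking group screening designs at several scales.

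\vspace{1cm}\noindent{\bf KEY WORDS:} Best subset regression; Deterministic compressed sensing; Disperser; Group screening; Restricted eigenvalue; Search design; Sure screening property.

\newpage

\section{Introduction}\label{sec:intro}

An experimenter often has many candidate factors, expects few of them to be active, and can afford fewer runs than there are factors. The data are then analyzed with the linear model
\begin{equation}\label{lm}\v{y}=\m{X}\vg{\beta}+\vg{\varepsilon},\end{equation}
in which the $n\times p$ matrix $\m{X}$ is chosen by the experimenter and $p>n$. Such a matrix is called a supersaturated design (Booth and Cox 1962; Lin 1993; Wu 1993). We consider two-level designs, whose entries are $\pm1$. Write $[p]=\{1,\ldots,p\}$, let $\s{A}_0=\{j:\beta_j\neq0\}$ be the true submodel, and put $d=|\s{A}_0|$ and $\beta_{\min}=\min_{j\in\s{A}_0}|\beta_j|$. A subscript $\s{A}\subset[p]$ selects columns of a matrix or entries of a vector. The Euclidean and $\ell_1$ norms are $\|\cdot\|$ and $\|\cdot\|_1$. Throughout, $p\geqslant3$ and $r=\lceil\log_2p\rceil$.

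The aim of screening is to retain $M$ variables that include $\s{A}_0$ (Fan and Lv 2008). Xiong (2012) proved a ``better fitting, better screening'' rule for this task: with high probability, every $M$-subset containing $\s{A}_0$ fits better than every $M$-subset that does not. The result was formulated for deterministic $\m{X}$ so as to cover supersaturated designs. It assumes that the active columns stay away from the span of any $M$ other columns, and guarantees for the lasso rest on the similar restricted eigenvalue condition (Bickel, Ritov and Tsybakov 2009). For an unfavorable $\m{X}$, a subset that fits well is hard to find (Foster, Karloff and Thaler 2015; Lin, Mirrokni and Woodruff 2026). The experimenter, who is free to choose $\m{X}$, therefore faces a basic question. Which designs satisfy these conditions, and how large can $M$ be?

A random design satisfies them with high probability when $n$ is of order $M\log(ep/M)$ (Raskutti, Wainwright and Yu 2010; Rudelson and Zhou 2013). But no efficient way is known to verify the design that was drawn, and in general such verification is NP-hard (Bandeira et al.\ 2013; Dobriban and Fan 2016). The construction of deterministic matrices with the same performance is a central problem of compressed sensing (DeVore 2007; Tao 2007). Bounds on pairwise correlations, which underlie the classical criteria for supersaturated designs, only reach $M$ of order $\sqrt n$. Bourgain et al.\ (2011) obtained the restricted isometry property for $M=n^{1/2+\epsilon_0}$ with a small $\epsilon_0>0$, and K\"ummerle and Mixon (2026) raised this to $M=n^{2/3-o(1)}$. Designs from expander graphs need only slightly more than $M$ runs (Berinde et al.\ 2008; de Castro 2014). They preserve the $\ell_1$ norm, however, and the eigenvalue bound that follows is only of order $1/M$. When $n$ is proportional to $p$, Guruswami, Lee and Razborov (2010) reach a nearly linear $M$, with a loss of $(\log p)^{O(\log\log\log p)}$.

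This paper gives explicit designs that reach $M=n^{1-\epsilon}$ with a constant restricted eigenvalue, and $M=n/(\log p)^{O(1)}$ with an inverse polylogarithmic one. The number of factors may be exponential in a power of $n$. The starting point is that screening uses only the smallest eigenvalue of each submodel, whereas a restricted isometry also bounds the largest. A lower bound can be assembled from parts. We stack several designs, each of which detects coefficients in one range of magnitudes, and a part that fails on a given vector does no harm.

Section \ref{sec:main} states the main results. The construction is described in Section \ref{sec:con}, and Section \ref{sec:scr} applies it to screening. Section \ref{sec:dis} discusses what remains open. The proofs are collected in the Appendix.

\section{Designs of nearly minimal run size}\label{sec:main}

One inequality covers all the conditions that we need.

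\begin{definition}\label{def:eff}
Let $M$ be a positive integer and $\kappa>0$. A two-level design $\m{X}$ is $(M,\kappa)$-efficient if
\begin{equation}\label{eff}
\|\m{X}\v{v}\|^2\geqslant\kappa n\|\v{v}\|^2\qquad\text{for all }\v{v}\in\mathbb{R}^p\text{ with }\|\v{v}\|_1\leqslant\sqrt M\,\|\v{v}\|.
\end{equation}
\end{definition}

Every vector with at most $M$ nonzero entries is covered by (\ref{eff}). Hence all eigenvalues of $\m{X}_{\s{A}}'\m{X}_{\s{A}}/n$ are at least $\kappa$ when $|\s{A}|\leqslant M$. In any such submodel, a least squares estimate has at most $1/\kappa$ times the variance that it would have under an orthogonal design with $n$ runs. Necessarily $\kappa\leqslant1$ and $n\geqslant\min\{M,p\}$. Condition (\ref{eff}) also covers the nearly sparse vectors that arise as errors of the lasso.

We call a family of designs explicit if a deterministic algorithm computes any prescribed column in time polynomial in $n$ and $\log p$.

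\begin{theorem}\label{th:main}
The following designs exist for all $p\geqslant3$ and $M\geqslant1$, and are explicit.
\begin{itemize}
\item[(i)] For each fixed integer $J\geqslant1$ and fixed $\delta\in(0,1)$, an $(M,(1-\delta)/J)$-efficient design with
$$n\leqslant M^{1+1/J+\delta}\,r^{C_1},$$
where $C_1$ depends only on $J$ and $\delta$.
\item[(ii)] An $(M,r^{-C_2})$-efficient design with
$$n\leqslant M\,r^{C_2},$$
where $C_2$ is an absolute constant.
\end{itemize}
\end{theorem}

The case $J=1$ is comparable to the classical quadratic bound. The case $J=3$ already goes beyond $M=n^{2/3}$, and the exponent tends to one as $J$ grows and $\delta$ decreases. If centered columns are wanted, append the rows of $-\m{X}$. This doubles $n$ and leaves $\m{X}'\m{X}/n$ unchanged.

In many experiments the candidate variables are not separate factors but the main effects and interactions of $r$ factors. The columns then cannot be set independently, and only the runs can be chosen. This is the search design problem of Srivastava (1975). Random runs are known to work (Haviv and Regev 2016; Burstein, Iosevich and Krause 2026), and Cheraghchi and Indyk (2017) gave explicit runs with an $\ell_1$ guarantee. Our first construction applies to this problem as it stands.

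\begin{theorem}\label{th:fac}
Let $p=2^r$. The design in Theorem \ref{th:main}(i) can be taken to be the model matrix of all $2^r$ factorial effects on $n$ runs of the $2^r$ factorial. That is, its entries are $(-1)^{\v{x}_u'\v{z}}$, where the columns are indexed by $\v{z}\in\{0,1\}^r$ and the rows by runs $\v{x}_1,\ldots,\v{x}_n\in\{0,1\}^r$. The runs form a union of regular fractions, with replication.
\end{theorem}

Thus any $M$ effects, of whatever orders, are jointly estimable with constant efficiency from $M^{1+\epsilon}r^{O(1)}$ specified runs. Two further consequences follow by well-known arguments (Kashin and Temlyakov 2007). The first needs neither exact sparsity nor random errors.

\begin{corollary}\label{co:cs}
Let $\m{X}$ be $(M,\kappa)$-efficient and let $1\leqslant k\leqslant M/16$. Suppose that (\ref{lm}) holds with any $\vg{\beta}\in\mathbb{R}^p$ and $\|\vg{\varepsilon}\|\leqslant\eta\sqrt n$. If $\hat{\vg{\beta}}$ minimizes $\|\v{b}\|_1$ subject to $\|\v{y}-\m{X}\v{b}\|\leqslant\eta\sqrt n$, then
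$$\|\hat{\vg{\beta}}-\vg{\beta}\|\leqslant\max\left\{\frac{2\eta}{\sqrt\kappa},\ \min_{|\s{S}|\leqslant k}\frac{\|\vg{\beta}_{[p]\setminus\s{S}}\|_1}{\sqrt k}\right\}.$$
\end{corollary}

This is the form of guarantee usually derived from the restricted isometry property. With Theorem \ref{th:main}(ii) it holds for $k(\log p)^{O(1)}$ explicit measurements.

\begin{corollary}\label{co:width}
For every $1\leqslant N\leqslant p$, one can construct in deterministic polynomial time a subspace of $\mathbb{R}^p$ of codimension at most $N$ on which
$$\|\v{v}\|\leqslant\sqrt{2r^{C_2}/N}\,\|\v{v}\|_1.$$
\end{corollary}

Up to the power of $\log p$, this is the bound attained by random subspaces, which is the best possible when $N\leqslant p/2$ (Kashin 1977; Garnaev and Gluskin 1984). For $N=\lfloor p/2\rfloor$ it gives distortion $(\log p)^{O(1)}$. The best earlier explicit bound known to us is the $(\log p)^{O(\log\log\log p)}$ of Guruswami, Lee and Razborov (2010).

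\section{Multiscale group screening}\label{sec:con}

We first explain why about $M$ runs should suffice. Suppose that a unit vector $\v{v}$ has $s$ entries of size about $s^{-1/2}$, and that $\|\v{v}\|_1\leqslant\sqrt M$. Divide the factors into about $s$ classes so that these entries fall in different classes, and make columns from different classes orthogonal. A typical class then carries $\ell_1$ mass $\sqrt M/s$. If the correlations within a class are well below $\sqrt{s/M}$, this mass cannot cancel an entry of size $s^{-1/2}$. Such correlations cost about $M/s$ runs per class, so the total is about $M$ whatever $s$ is. Since $s$ and the positions of the entries are unknown, we use several values of $s$, and several divisions for each.

Isolating large entries scale by scale and then reducing the interference within each class is the idea behind the randomized sketch of Gilbert et al.\ (2007); see also Berinde et al.\ (2008). Indyk (2007) and Guruswami, Lee and Razborov (2010) combined expanding graphs with incoherent local codes. The additional point here is inequality (\ref{block}) below. It uses only pairwise correlations within classes, makes no assumption on how the small entries are distributed, and can be summed over the scales.

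\subsection{The basic block}\label{subsec:block}

A grouping is a map $g:[p]\to\{0,1\}^w$, and its classes are its nonempty fibers. Let $f_i$ be the polynomial of degree less than $r$ whose coefficients are the binary digits of $i-1$. Let $Q\geqslant2$ be a power of two, and identify the field $\F_Q$ with a space of binary vectors. For $a\in\F_Q$, give factor $i$ the binary label $\ell(i)=(g(i),f_i(a))$. Let $\m{B}(g,a)$ be the $2^wQ\times p$ matrix with entries $(-1)^{\v{u}'\ell(i)}$, where $\v{u}$ ranges over all binary vectors of the same length as the labels.

Two columns of $\m{B}(g,a)$ are equal if their labels agree and orthogonal otherwise. It is therefore a group screening design in the sense of Watson (1961). Two factors in the same class of $g$ share a label for fewer than $r$ values of $a$, as in the constructions of Kautz and Singleton (1964) and DeVore (2007).

\begin{proposition}\label{pr:block}
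Let $\v{v}\in\mathbb{R}^p$, and let $0\leqslant c_i\leqslant\min\{|v_i|,\bar c\}$ for $i\in[p]$. Then
\begin{equation}\label{block}
\frac1Q\sum_{a\in\F_Q}\frac{\|\m{B}(g,a)\v{v}\|^2}{2^wQ}\ \geqslant\ \sum_{\s{C}}\max_{i\in\s{C}}c_i^2-\frac{2r\bar c}{Q}\,\|\v{v}\|_1,
\end{equation}
where $\s{C}$ ranges over the classes of $g$.
\end{proposition}

\subsection{Stacking the blocks}\label{subsec:stack}

Let $\s{G}$ be a list of $D$ groupings with a common range $\{0,1\}^w$, where $D$ is a power of two. Its cost is $\mathrm{cost}(\s{G})=2^wD$. We say that $\s{G}$ is $\theta$-separating on $(s,s']$ if
$$\frac1D\sum_{g\in\s{G}}|g(\s{S})|\geqslant\theta|\s{S}|\qquad\text{for all }\s{S}\subset[p]\text{ with }s<|\s{S}|\leqslant s'.$$

Fix $\delta\in(0,1/2)$ and $\theta\in(0,1]$, put $m=\min\{p,\lceil M/\delta\rceil\}$, and choose integers $0=s_0<s_1<\cdots<s_J=m$. For $j=1,\ldots,J$, take a list $\s{G}_j$ that is $\theta$-separating on $(s_{j-1},s_j]$. Let $Q_j$ be the smallest power of two with
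\begin{equation}\label{Q}
Q_j\geqslant\frac{2Jr}{\delta\theta}\sqrt{\frac{M}{s_{j-1}+1}}.
\end{equation}
The $j$th layer is the stack of all blocks $\m{B}(g,a)$ with $g\in\s{G}_j$ and $a\in\F_{Q_j}$. It has $\mathrm{cost}(\s{G}_j)Q_j^2$ rows, which is a power of two. Replicate each layer until it has as many rows as the largest one. The design $\m{X}$ is the stack of the $J$ replicated layers.

\begin{proposition}\label{pr:stack}
The design $\m{X}$ is $(M,(1-2\delta)\theta/J)$-efficient, and
\begin{equation}\label{runs}
n\leqslant\frac{16J^3r^2}{\delta^2\theta^2}\,M\max_{1\leqslant j\leqslant J}\frac{\mathrm{cost}(\s{G}_j)}{s_{j-1}+1}.
\end{equation}
\end{proposition}

\subsection{Two choices of groupings}\label{subsec:lists}

It remains to find separating lists whose cost is not much larger than the size of the sets that they separate. Two published constructions supply them. The expanders of Guruswami, Umans and Vadhan (2009) give $\theta$ close to one. The dispersers of Ta-Shma, Umans and Zuckerman (2007) give a smaller $\theta$ at a lower cost. They are usable here because (\ref{block}) needs only one large entry from each class, and treats all the other entries of the class as interference.

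\begin{proposition}\label{pr:lists}
Let $1\leqslant K\leqslant p$ be an integer. The following lists exist, and their groupings can be evaluated in time polynomial in $r$.
\begin{itemize}
\item[(a)] For fixed $\delta\in(0,1)$, a list that is $(1-\delta)$-separating on $(0,K]$ and has cost at most $K^{1+\delta}r^{C_3}$, where $C_3$ depends only on $\delta$. Each of its groupings is linear over $\F_2$ in the binary digits of $i-1$.
\item[(b)] If $K$ is a power of two, a list that is $r^{-C_4}$-separating on $(K-1,2K-1]$ and has cost at most $Kr^{C_4}$, where $C_4$ is an absolute constant.
\end{itemize}
\end{proposition}

Part (i) of Theorem \ref{th:main} uses the lists in (a) with $s_j\approx m^{j/J}$. Part (ii) uses those in (b) with $s_j\approx2^j$.

\section{Screening with the new designs}\label{sec:scr}

In this section $\vg{\varepsilon}\sim N(\v{0},\sigma^2\m{I})$ with $\sigma>0$, and $d\geqslant1$. The arguments are standard once (\ref{eff}) is available. We give them to show that no bound on the largest eigenvalue is needed.

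\subsection{The ``better fitting, better screening'' rule}\label{subsec:rule}

Let $\mathrm{RSS}(\s{A})$ be the residual sum of squares of the submodel $\s{A}$. Let $\mathfrak{A}_0$ consist of the $M$-subsets of $[p]$ that contain $\s{A}_0$, and $\mathfrak{A}_1$ of the remaining $M$-subsets.

\begin{theorem}\label{th:rule}
Let $d\leqslant M<p$ and let $\m{X}$ be $(2M,\kappa)$-efficient. If $\kappa n\beta_{\min}^2\geqslant32\sigma^2M\log p$, then
$$\P\left(\max_{\s{A}\in\mathfrak{A}_0}\mathrm{RSS}(\s{A})<\min_{\s{A}\in\mathfrak{A}_1}\mathrm{RSS}(\s{A})\right)\geqslant1-2p^{-M}.$$
\end{theorem}

The assumptions of Xiong (2012) restrict $M$ to be $o(\sqrt n)$. By Theorems \ref{th:main} and \ref{th:rule}, the rule holds under explicit designs for $M=n^{1-\epsilon}$, with $\beta_{\min}/\sigma$ bounded below and $\log p$ up to a small power of $n$.

\subsection{Finding the true submodel}\label{subsec:alg}

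The rule does not say how to find a subset that fits well. For an efficient design this can be done by the multi-stage lasso of Zhang (2013). Put $\lambda=4\sigma\sqrt{\log p/n}$ and $\s{S}_0=\emptyset$. For $k=1,2,\ldots$, compute
\begin{equation}\label{alg}
\begin{aligned}
\vg{\beta}^{(k)}&\in\arg\min_{\v{b}}\Big\{\frac1{2n}\|\v{y}-\m{X}\v{b}\|^2+\lambda\sum_{j\notin\s{S}_{k-1}}|b_j|\Big\},\\
\s{S}_k&=\big\{j:|\beta^{(k)}_j|>2\lambda/\kappa\big\}.
\end{aligned}
\end{equation}
Each step is a convex quadratic program, and $\vg{\beta}^{(1)}$ is the lasso (Tibshirani 1996). The value of $\kappa$ is known from the construction, and $d$ need not be known.

\begin{theorem}\label{th:alg}
Let $\m{X}$ be $(M,\kappa)$-efficient and let $d\leqslant M/18$. With probability at least $1-2/p$, both of the following hold.
\begin{itemize}
\item[(a)] $\|\vg{\beta}^{(1)}-\vg{\beta}\|^2\leqslant36\sigma^2d\log p/(\kappa^2n)$.
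\item[(b)] If $\beta_{\min}\geqslant20\sigma\kappa^{-1}\sqrt{\log p/n}$, then for every $k>\log_4d$ we have $\s{S}_k=\s{A}_0$, and $\vg{\beta}^{(k+1)}$ is the least squares estimator under $\s{A}_0$.
\end{itemize}
\end{theorem}

For the designs of Theorem \ref{th:main}(i), $\kappa$ is a constant. No two-level design with $n$ runs, random or not, has minimax risk of smaller order than $\sigma^2d\log(p/d)/n$ (Cand\`es and Davenport 2013). So (a) is optimal up to a constant when $d\leqslant p^{1-\epsilon}$. The signal strength in (b) is also of the optimal order, as Fano's inequality shows already for $d=1$.

\section{Discussion}\label{sec:dis}

We have shown that explicit two-level designs can screen almost as many active factors as they have runs. Up to the factors in Theorem \ref{th:main}, they give the guarantees for screening and estimation that random designs give, and there is no design left to verify.

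The designs are not restricted isometries. If $p\geqslant nM$, then in any block some $M$ factors have the same column. For a block of the last layer this forces a large eigenvalue, because that layer has few blocks. The explicit construction of restricted isometries with $M=n^{1-\epsilon}$ therefore remains open. For the same reason, our results do not apply to algorithms whose analysis needs the largest eigenvalue, such as the thresholding iteration of Xiong (2012).

Two quantitative questions also remain. In part (i) the efficiency is about $1/J$, because a given vector may be detected by only one of the $J$ layers. We do not know whether efficiency close to one can be attained explicitly with $M^{1+\epsilon}$ runs. In addition, the powers of $\log p$ are large and have not been optimized. The results are asymptotic, and we make no claim about the small run sizes of physical experiments. Proposition \ref{pr:stack} turns any improvement in the separating lists into an improvement in the designs.

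\section*{Appendix}

We use two published results. The first is Theorem 3.3 of Guruswami, Umans and Vadhan (2009).

\begin{lemma}\label{le:guv}
Let $q$ be a prime power, let $h$ and $t$ be positive integers, and let $E$ be an irreducible polynomial of degree $r$ over $\F_q$. For a polynomial $f$ over $\F_q$ of degree less than $r$ and $b\in\F_q$, put
$$\Gamma(f,b)=\big(b,\ f(b),\ (f^h\bmod E)(b),\ \ldots,\ (f^{h^{t-1}}\bmod E)(b)\big).$$
Then every set $\s{S}$ of at most $h^t$ such polynomials satisfies
$$|\Gamma(\s{S}\times\F_q)|\geqslant\big(q-(r-1)(h-1)t\big)|\s{S}|.$$
\end{lemma}

The second is the disperser of Ta-Shma, Umans and Zuckerman (2007), which has seed length and entropy loss $O(\log r)$. We take its error to be $1/2$.

\begin{lemma}\label{le:tuz}
There is an absolute constant $c$ with the following property. For all integers $r\geqslant2$ and $0\leqslant k\leqslant r$, there is a list of $D$ maps from $\{0,1\}^r$ to $\{0,1\}^w$, computable in time polynomial in $r$, such that $D$ is a power of two, $D\leqslant r^c$, $2^w\geqslant2^k/r^c$, and the images of any set of $2^k$ points together cover at least $2^{w-1}$ points.
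\end{lemma}

\vspace{4mm}\noindent\emph{Proof of Proposition \ref{pr:block}.} Columns with different labels are orthogonal, so
\begin{equation}\label{labels}
\frac{\|\m{B}(g,a)\v{v}\|^2}{2^wQ}=\sum_{\s{C}}\sum_{b\in\F_Q}\Big(\sum_{l\in\s{C}:\,f_l(a)=b}v_l\Big)^2.
\end{equation}
Fix a class $\s{C}$, and choose $i\in\s{C}$ with the largest $c_i$. Let $e(a)$ be the sum of $|v_l|$ over those $l\in\s{C}\setminus\{i\}$ for which $f_l(a)=f_i(a)$. Keeping only the term $b=f_i(a)$, we see that $\s{C}$ contributes to (\ref{labels}) at least
$$\big(|v_i|-e(a)\big)_+^2\geqslant\big(c_i-e(a)\big)_+^2\geqslant c_i^2-2c_ie(a)\geqslant c_i^2-2\bar c\,e(a),$$
where $x_+=\max\{x,0\}$. For $l\neq i$, the polynomial $f_l-f_i$ is nonzero and has fewer than $r$ roots. Hence the average of $e(a)$ over $a\in\F_Q$ is at most $(r/Q)\|\v{v}_{\s{C}}\|_1$. Averaging over $a$ and summing over the classes gives (\ref{block}). \hfill$\square$

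\vspace{4mm}\noindent\emph{Proof of Proposition \ref{pr:stack}.} Since $s_{j-1}+1\leqslant m\leqslant2M/\delta$, the right-hand side of (\ref{Q}) exceeds one. Hence $Q_j\geqslant2$, and $Q_j$ is less than twice that right-hand side. As $n=J\max_j\mathrm{cost}(\s{G}_j)Q_j^2$, this proves (\ref{runs}).

Let $\|\v{v}\|=1$ and $\|\v{v}\|_1\leqslant\sqrt M$. Rank the factors by decreasing $|v_i|$, breaking ties arbitrarily, and write $v_{(1)}\geqslant\cdots\geqslant v_{(p)}$ for the ordered absolute values. Let $L_j$ be the average over $g\in\s{G}_j$ of the left-hand side of (\ref{block}) with $Q=Q_j$. The replicated layers have equal numbers of rows, and so do the blocks within a layer. Therefore
\begin{equation}\label{avg}
\frac{\|\m{X}\v{v}\|^2}{n}=\frac1J\sum_{j=1}^JL_j.
\end{equation}

Fix $j$ and put $\bar c=v_{(s_{j-1}+1)}$, so that $\bar c\leqslant(s_{j-1}+1)^{-1/2}$. Let $c_i=\min\{|v_i|,\bar c\}$ if factor $i$ has rank at most $s_j$, and let $c_i=0$ otherwise. For $0\leqslant z<\bar c^{\,2}$, the set $\s{S}_z=\{i:c_i^2>z\}$ contains the $s_{j-1}+1$ factors of highest rank and has at most $s_j$ elements. For every grouping $g$,
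$$\sum_{\s{C}}\max_{i\in\s{C}}c_i^2=\int_0^{\bar c^{\,2}}|g(\s{S}_z)|\,dz,$$
because $|g(\s{S}_z)|$ is the number of classes whose maximum exceeds $z$. By the separating property, the average of this quantity over $g\in\s{G}_j$ is at least
$$\theta\int_0^{\bar c^{\,2}}|\s{S}_z|\,dz=\theta\sum_{i=1}^pc_i^2\geqslant\theta\sum_{s_{j-1}<k\leqslant s_j}v_{(k)}^2.$$
By (\ref{Q}), the last term in (\ref{block}) satisfies
$$\frac{2r\bar c}{Q_j}\,\|\v{v}\|_1\leqslant\frac{2r}{Q_j}\sqrt{\frac{M}{s_{j-1}+1}}\leqslant\frac{\delta\theta}{J}.$$
Proposition \ref{pr:block} now gives
$$L_j\geqslant\theta\sum_{s_{j-1}<k\leqslant s_j}v_{(k)}^2-\frac{\delta\theta}{J},\qquad\text{and so}\qquad\sum_{j=1}^JL_j\geqslant\theta\sum_{k\leqslant m}v_{(k)}^2-\delta\theta.$$

If $m=p$, the last sum equals one. Otherwise $m\geqslant M/\delta$, and
$$\sum_{k>m}v_{(k)}^2\leqslant v_{(m)}\|\v{v}\|_1\leqslant\frac{\|\v{v}\|_1^2}{m}\leqslant\delta.$$
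In both cases (\ref{avg}) is at least $(1-2\delta)\theta/J$. \hfill$\square$

\vspace{4mm}\noindent\emph{Proof of Proposition \ref{pr:lists}.} For (a), let $h$ be the smallest power of two that is at least $(2r^2/\delta)^{1/\delta}$, and let $q$ be the smallest power of two that is at least $r^2h/\delta$. Then $q\leqslant2r^2h/\delta\leqslant h^{1+\delta}$. Let $t$ be the smallest positive integer with $h^t\geqslant K$. Then $t\leqslant r$ and $h^t\leqslant hK$. For $b\in\F_q$, let $g_b(i)$ consist of the last $t$ components of $\Gamma(f_i,b)$, written in binary. By Lemma \ref{le:guv}, for $|\s{S}|\leqslant K$,
$$\sum_{b\in\F_q}|g_b(\s{S})|\geqslant(q-r^2h)|\s{S}|\geqslant(1-\delta)q|\s{S}|.$$
The cost is $q^{t+1}\leqslant q(hK)^{1+\delta}$. Both $q$ and $h$ are bounded by a power of $r$ that depends only on $\delta$, since $r\geqslant2$. Raising to the power $h$ is additive in characteristic two, and so are reduction modulo $E$ and evaluation at $b$. Hence $g_b$ is linear over $\F_2$, as was also used by Cheraghchi and Indyk (2017). The field $\F_q$ and the polynomial $E$ can be found deterministically in time polynomial in $r$ (Shoup 1990).

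For (b), apply Lemma \ref{le:tuz} with $2^k=K$, identifying $i$ with the binary digits of $i-1$. If $K\leqslant|\s{S}|<2K$, then $\s{S}$ contains a set of $K$ points, and so
$$\frac1D\sum_g|g(\s{S})|\geqslant\frac{2^{w-1}}{D}\geqslant\frac{K}{2r^{2c}}\geqslant\frac{|\s{S}|}{4r^{2c}}.$$
A set of $K$ points has at most $KD$ images in total. Thus $2^{w-1}\leqslant KD$, and the cost is at most $2Kr^{2c}$. We may take $C_4=2c+2$. \hfill$\square$

\vspace{4mm}\noindent\emph{Proof of Theorem \ref{th:main}.} For (i), use the construction of Section \ref{subsec:stack} with $\delta'=\delta/3$ in place of $\delta$ and with $\theta=1-\delta'$. Let $s_1<\cdots<s_{J'}$ be the distinct values among $\lfloor m^{j/J}\rfloor$, $j=1,\ldots,J$. Then $J'\leqslant J$, $s_{J'}=m$, and $s_j\leqslant m^{1/J}(s_{j-1}+1)$ for every $j$. Take $\s{G}_j$ from Proposition \ref{pr:lists}(a) with $K=s_j$ and parameter $\delta'$. We have
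$$\frac{\mathrm{cost}(\s{G}_j)}{s_{j-1}+1}\leqslant m^{1/J+\delta'}r^{C_3},\qquad m\leqslant6M/\delta.$$
By Proposition \ref{pr:stack}, the efficiency is at least $(1-2\delta')(1-\delta')/J'\geqslant(1-\delta)/J$. The bound on $n$ follows from (\ref{runs}), since constants can be absorbed into a power of $r\geqslant2$.

For (ii), take $\delta=1/4$, $\theta=r^{-C_4}$, $J=\lceil\log_2(m+1)\rceil\leqslant r+1$, and $s_j=\min\{2^j-1,m\}$. Take $\s{G}_j$ from Proposition \ref{pr:lists}(b) with $K=s_{j-1}+1=2^{j-1}\leqslant p$. By Proposition \ref{pr:stack}, the efficiency is at least $r^{-C_4}/(2r+2)$, and $n\leqslant256(r+1)^3r^{2+3C_4}M$. Both claims hold with a suitable $C_2$.

In either case, computing column $i$ requires at most $n$ evaluations of a grouping and of $f_i$. The fields $\F_{Q_j}$ have at most $n$ elements and can be constructed by exhaustive search. So the designs are explicit. \hfill$\square$

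\vspace{4mm}\noindent\emph{Proof of Theorem \ref{th:fac}.} Let $\v{z}\in\F_2^r$ be the vector of binary digits of $i-1$. In the proof of Theorem \ref{th:main}(i), both $g(i)$ and $f_i(a)$ are linear in $\v{z}$. Hence the label in a given block is $\ell(i)=\m{L}\v{z}$ for a matrix $\m{L}$ over $\F_2$, and the entries of the block are $(-1)^{(\m{L}'\v{u})'\v{z}}$. Row $\v{u}$ is therefore the run $\m{L}'\v{u}$ of the factorial. As $\v{u}$ varies, these runs cover a subgroup of $\F_2^r$, each point equally often. Such a subgroup is a regular fraction. \hfill$\square$

\vspace{4mm}\noindent\emph{Proof of Corollary \ref{co:cs}.} Put $\v{v}=\hat{\vg{\beta}}-\vg{\beta}$. Then $\|\m{X}\v{v}\|\leqslant2\eta\sqrt n$. If $\|\v{v}\|_1\leqslant\sqrt M\|\v{v}\|$, then (\ref{eff}) gives $\|\v{v}\|\leqslant2\eta/\sqrt\kappa$. Otherwise, let $|\s{S}|\leqslant k$. From $\|\hat{\vg{\beta}}\|_1\leqslant\|\vg{\beta}\|_1$ we obtain
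$$4\sqrt k\,\|\v{v}\|\leqslant\|\v{v}\|_1\leqslant2\|\v{v}_{\s{S}}\|_1+2\|\vg{\beta}_{[p]\setminus\s{S}}\|_1\leqslant2\sqrt k\,\|\v{v}\|+2\|\vg{\beta}_{[p]\setminus\s{S}}\|_1,$$
which gives the second bound. \hfill$\square$

\vspace{4mm}\noindent\emph{Proof of Corollary \ref{co:width}.} If $N<r^{C_2}$, take the whole space. Otherwise take the kernel of the design in Theorem \ref{th:main}(ii) with $M=\lfloor N/r^{C_2}\rfloor\geqslant N/(2r^{C_2})$. Its codimension is at most $N$. By (\ref{eff}), each nonzero vector in it satisfies $\|\v{v}\|_1>\sqrt M\|\v{v}\|$. \hfill$\square$

\vspace{4mm}\noindent\emph{Proof of Theorem \ref{th:rule}.} For $\s{A}\in\mathfrak{A}_0$ we have $\mathrm{RSS}(\s{A})\leqslant\|\vg{\varepsilon}\|^2$. For $\s{A}\in\mathfrak{A}_1$, let $\m{P}$ be the projection onto the span of $\m{X}_{\s{A}}$, and put $\vg{\mu}=(\m{I}-\m{P})\m{X}\vg{\beta}$. Then $\vg{\mu}=\m{X}\v{v}$ for a vector $\v{v}$ that is supported on $\s{A}\cup\s{A}_0$ and agrees with $\vg{\beta}$ on $\s{A}_0\setminus\s{A}\neq\emptyset$. With $t=2M\log p$, condition (\ref{eff}) gives $\|\vg{\mu}\|^2\geqslant\kappa n\beta_{\min}^2\geqslant16\sigma^2t$. Moreover,
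$$\mathrm{RSS}(\s{A})-\|\vg{\varepsilon}\|^2=\|\vg{\mu}\|^2+2\vg{\mu}'\vg{\varepsilon}-\|\m{P}\vg{\varepsilon}\|^2.$$
The normal tail bound gives $\vg{\mu}'\vg{\varepsilon}\geqslant-\sigma\sqrt{2t}\,\|\vg{\mu}\|$ except with probability $e^{-t}$. By Lemma 1 of Laurent and Massart (2000),
$$\|\m{P}\vg{\varepsilon}\|^2\leqslant\sigma^2\big(M+2\sqrt{Mt}+2t\big)\leqslant4\sigma^2t$$
except with probability $e^{-t}$. When both bounds hold,
$$\mathrm{RSS}(\s{A})-\|\vg{\varepsilon}\|^2\geqslant\big(1-\sqrt2/2-1/4\big)\|\vg{\mu}\|^2>0.$$
A union bound over the at most $p^M$ members of $\mathfrak{A}_1$ finishes the proof. \hfill$\square$

\vspace{4mm}\noindent\emph{Proof of Theorem \ref{th:alg}.} Let $\vg{\beta}^\circ$ be the least squares estimator under $\s{A}_0$, extended by zeros, and put $\v{w}=\m{X}'(\v{y}-\m{X}\vg{\beta}^\circ)/n$. Then $\v{w}_{\s{A}_0}=\v{0}$. For $j\notin\s{A}_0$, the variable $w_j$ is centered normal with variance at most $\sigma^2/n$. For $j\in\s{A}_0$, the variable $\beta_j^\circ-\beta_j$ is centered normal with variance at most $\sigma^2/(\kappa n)$. Hence, with probability at least $1-2/p$,
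\begin{equation}\label{event}
|w_j|\leqslant\lambda/2\quad(j\notin\s{A}_0),\qquad|\beta_j^\circ-\beta_j|\leqslant\lambda/(2\sqrt\kappa)\quad(j\in\s{A}_0).
\end{equation}
We work on this event.

Let $e_k$ be the size of the symmetric difference of $\s{S}_k$ and $\s{A}_0$, so that $e_0=d$. Suppose that $e_{k-1}\leqslant d$. Write $\s{S}=\s{S}_{k-1}$, $\s{U}=\s{S}\cup\s{A}_0$ and $\v{v}=\vg{\beta}^{(k)}-\vg{\beta}^\circ$. The optimality condition for (\ref{alg}), convexity of the penalty, and (\ref{event}) give
\begin{align*}
\frac{\|\m{X}\v{v}\|^2}{n}&\leqslant\v{w}'\v{v}+\lambda\sum_{j\notin\s{S}}\big(|\beta_j^\circ|-|\beta_j^{(k)}|\big)\\
&\leqslant\lambda\|\v{v}_{\s{A}_0\setminus\s{S}}\|_1+\frac\lambda2\|\v{v}_{\s{S}\setminus\s{A}_0}\|_1-\frac\lambda2\|\v{v}_{[p]\setminus\s{U}}\|_1.
\end{align*}
The left-hand side is nonnegative and $|\s{U}|\leqslant2d$. Thus $\|\v{v}\|_1\leqslant3\|\v{v}_{\s{U}}\|_1\leqslant\sqrt{18d}\,\|\v{v}\|$, and (\ref{eff}) applies. It yields $\kappa\|\v{v}\|^2\leqslant\lambda\sqrt{e_{k-1}}\,\|\v{v}\|$, that is,
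\begin{equation}\label{contr}
\|\vg{\beta}^{(k)}-\vg{\beta}^\circ\|\leqslant\lambda\sqrt{e_{k-1}}/\kappa.
\end{equation}
For $k=1$, combining (\ref{contr}) with (\ref{event}) and $\kappa\leqslant1$ gives $\|\vg{\beta}^{(1)}-\vg{\beta}\|\leqslant3\lambda\sqrt d/(2\kappa)$. This is (a).

In (b) we have $\beta_{\min}\geqslant5\lambda/\kappa$, so $|\beta_j^\circ|\geqslant4\lambda/\kappa$ for $j\in\s{A}_0$. Every index in the symmetric difference of $\s{S}_k$ and $\s{A}_0$ therefore has $|v_j|\geqslant2\lambda/\kappa$, and (\ref{contr}) gives $e_k\leqslant e_{k-1}/4$. By induction, $e_k\leqslant4^{-k}d$. Hence $e_k=0$ for $k>\log_4d$, and then $\vg{\beta}^{(k+1)}=\vg{\beta}^\circ$ by (\ref{contr}). \hfill$\square$

\vspace{1cm}
\noindent{\Large\bf References}

{\footnotesize\begin{description}

\item{} Bandeira, A. S., Dobriban, E., Mixon, D. G. and Sawin, W. F. (2013) ``Certifying the Restricted Isometry Property is Hard,'' \textit{IEEE Transactions on Information Theory}, \textbf{59}, 3448--3450.

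\item{} Berinde, R., Gilbert, A. C., Indyk, P., Karloff, H. and Strauss, M. J. (2008) ``Combining Geometry and Combinatorics: A Unified Approach to Sparse Signal Recovery,'' \textit{Proceedings of the 46th Allerton Conference}, 798--805.

\item{} Bickel, P. J., Ritov, Y. and Tsybakov, A. B. (2009) ``Simultaneous Analysis of Lasso and Dantzig Selector,'' \textit{The Annals of Statistics}, \textbf{37}, 1705--1732.

\item{} Booth, K. H. V. and Cox, D. R. (1962) ``Some Systematic Supersaturated Designs,'' \textit{Technometrics}, \textbf{4}, 489--495.

\item{} Bourgain, J., Dilworth, S., Ford, K., Konyagin, S. and Kutzarova, D. (2011) ``Explicit Constructions of RIP Matrices and Related Problems,'' \textit{Duke Mathematical Journal}, \textbf{159}, 145--185.

\item{} Burstein, W., Iosevich, A. and Krause, B. (2026) ``Fourier Ratio and Restricted Isometry via Entropic Descent,'' arXiv:2609.22568.

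\item{} Cand\`es, E. J. and Davenport, M. A. (2013) ``How Well Can We Estimate a Sparse Vector?'' \textit{Applied and Computational Harmonic Analysis}, \textbf{34}, 317--323.

\item{} Cheraghchi, M. and Indyk, P. (2017) ``Nearly Optimal Deterministic Algorithm for Sparse Walsh--Hadamard Transform,'' \textit{ACM Transactions on Algorithms}, \textbf{13}, Article 34.

\item{} de Castro, Y. (2014) ``Optimal Designs for Lasso and Dantzig Selector Using Expander Codes,'' \textit{IEEE Transactions on Information Theory}, \textbf{60}, 7293--7299.

\item{} DeVore, R. A. (2007) ``Deterministic Constructions of Compressed Sensing Matrices,'' \textit{Journal of Complexity}, \textbf{23}, 918--925.

\item{} Dobriban, E. and Fan, J. (2016) ``Regularity Properties for Sparse Regression,'' \textit{Communications in Mathematics and Statistics}, \textbf{4}, 1--19.

\item{} Fan, J. and Lv, J. (2008) ``Sure Independence Screening for Ultrahigh Dimensional Feature Space,'' \textit{Journal of the Royal Statistical Society, Ser. B}, \textbf{70}, 849--911.

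\item{} Foster, D., Karloff, H. and Thaler, J. (2015) ``Variable Selection is Hard,'' \textit{Proceedings of the 28th Conference on Learning Theory}, 696--709.

\item{} Garnaev, A. Y. and Gluskin, E. D. (1984) ``On Widths of the Euclidean Ball,'' \textit{Soviet Mathematics Doklady}, \textbf{30}, 200--204.

\item{} Gilbert, A. C., Strauss, M. J., Tropp, J. A. and Vershynin, R. (2007) ``One Sketch for All: Fast Algorithms for Compressed Sensing,'' \textit{Proceedings of the 39th ACM Symposium on Theory of Computing}, 237--246.

\item{} Guruswami, V., Lee, J. R. and Razborov, A. (2010) ``Almost Euclidean Subspaces of $\ell_1^N$ via Expander Codes,'' \textit{Combinatorica}, \textbf{30}, 47--68.

\item{} Guruswami, V., Umans, C. and Vadhan, S. (2009) ``Unbalanced Expanders and Randomness Extractors from Parvaresh--Vardy Codes,'' \textit{Journal of the ACM}, \textbf{56}, Article 20.

\item{} Haviv, I. and Regev, O. (2016) ``The Restricted Isometry Property of Subsampled Fourier Matrices,'' \textit{Proceedings of the 27th ACM--SIAM Symposium on Discrete Algorithms}, 288--297.

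\item{} Indyk, P. (2007) ``Uncertainty Principles, Extractors, and Explicit Embeddings of $\ell_2$ into $\ell_1$,'' \textit{Proceedings of the 39th ACM Symposium on Theory of Computing}, 615--620.

\item{} Kashin, B. S. (1977) ``Diameters of Some Finite-Dimensional Sets and Classes of Smooth Functions,'' \textit{Mathematics of the USSR--Izvestiya}, \textbf{11}, 317--333.

\item{} Kashin, B. S. and Temlyakov, V. N. (2007) ``A Remark on Compressed Sensing,'' \textit{Mathematical Notes}, \textbf{82}, 748--755.

\item{} Kautz, W. H. and Singleton, R. C. (1964) ``Nonrandom Binary Superimposed Codes,'' \textit{IEEE Transactions on Information Theory}, \textbf{10}, 363--377.

\item{} K\"ummerle, C. and Mixon, D. G. (2026) ``Explicit Restricted Isometries with $k=m^{2/3-o(1)}$,'' arXiv:2611.14475.

\item{} Laurent, B. and Massart, P. (2000) ``Adaptive Estimation of a Quadratic Functional by Model Selection,'' \textit{The Annals of Statistics}, \textbf{28}, 1302--1338.

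\item{} Lin, D. K. J. (1993) ``A New Class of Supersaturated Designs,'' \textit{Technometrics}, \textbf{35}, 28--31.

\item{} Lin, H., Mirrokni, V. and Woodruff, D. P. (2026) ``The Condition-Number Barrier in Sparse Least Squares,'' arXiv:2608.02588.

\item{} Raskutti, G., Wainwright, M. J. and Yu, B. (2010) ``Restricted Eigenvalue Properties for Correlated Gaussian Designs,'' \textit{Journal of Machine Learning Research}, \textbf{11}, 2241--2259.

\item{} Rudelson, M. and Zhou, S. (2013) ``Reconstruction from Anisotropic Random Measurements,'' \textit{IEEE Transactions on Information Theory}, \textbf{59}, 3434--3447.

\item{} Shoup, V. (1990) ``New Algorithms for Finding Irreducible Polynomials over Finite Fields,'' \textit{Mathematics of Computation}, \textbf{54}, 435--447.

\item{} Srivastava, J. N. (1975) ``Designs for Searching Non-negligible Effects,'' in \textit{A Survey of Statistical Design and Linear Models}, Amsterdam: North-Holland, 507--519.

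\item{} Tao, T. (2007) ``Open Question: Deterministic UUP Matrices,'' \textit{What's New}, July 2, 2007.

\item{} Ta-Shma, A., Umans, C. and Zuckerman, D. (2007) ``Lossless Condensers, Unbalanced Expanders, and Extractors,'' \textit{Combinatorica}, \textbf{27}, 213--240.

\item{} Tibshirani, R. (1996) ``Regression Shrinkage and Selection via the Lasso,'' \textit{Journal of the Royal Statistical Society, Ser. B}, \textbf{58}, 267--288.

\item{} Watson, G. S. (1961) ``A Study of the Group Screening Method,'' \textit{Technometrics}, \textbf{3}, 371--388.

\item{} Wu, C. F. J. (1993) ``Construction of Supersaturated Designs through Partially Aliased Interactions,'' \textit{Biometrika}, \textbf{80}, 661--669.

\item{} Xiong, S. (2012) ``Better Subset Regression,'' arXiv:1212.0634.

\item{} Zhang, T. (2013) ``Multi-stage Convex Relaxation for Feature Selection,'' \textit{Bernoulli}, \textbf{19}, 2277--2293.

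\end{description}}

\end{document}
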